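# Length-independent decomposition of strings with applications to edit distance sketching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized decomposition of strings into blocks, each generated by a grammar with $O(k\log^2 k)$ rules, however long the string is. With good probability, two strings at edit distance at most $k$ get the same number of blocks, and their distance is the sum of the distances of corresponding blocks. From this we build a sketch for exact edit distance with $k\cdot 2^{O(\sqrt{\log k\log\log k})}$ bits, again independent of the length $n$. The previous bounds were $O(k\log^3 n\log^* n)$ for the grammars, and $O(k^2\log^3 n)$ or $k\cdot2^{O(\sqrt{\log n\log\log n})}$ for the sketch. We also prove that a rolling sketch for edit distance needs $\Omega(k^2)$ bits, which matches the known upper bound up to polylogarithmic factors.

## 1 Introduction

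The edit distance $\mathrm{ED}(x,y)$ is the least number of insertions, deletions and substitutions of single symbols that turn $x$ into $y$. A sketch with threshold $k$ is a short summary of a string, computed with public randomness. The sketches of $x$ and $y$ alone must reveal $\mathrm{ED}(x,y)$ if it is at most $k$, and must otherwise reveal that it exceeds $k$.

For strings of length at most $n$, Belazzougui and Zhang [BZ16] obtained sketches of size $\widetilde O(k^8)$, where $\widetilde O$ hides factors polylogarithmic in $n$. Jin, Nelson and Wu [JNW21] reached $\widetilde O(k^3)$ and gave a lower bound of $\Omega(k)$. Kociumaka, Porat and Starikovskaya [KPS21] reached $O(k^2\log^3 n)$. Bhattacharya and Koucký [BK23] then showed how to cut two strings, separately, into blocks that follow an optimal alignment and have grammars of size $O(k\log^3 n\log^* n)$. Koucký and Saks [KS24] used that decomposition to get sketches of size $k\cdot 2^{O(\sqrt{\log n\log\log n})}$.

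The last bound does not improve on the quadratic one when $k\le 2^{\sqrt{\log n}}$. Its overhead comes from the Ostrovsky–Rabani embedding of edit distance into $\ell_1$ [OR07]. According to a recent preprint [Ope26], the distortion of that embedding is optimal up to the constant in the exponent, so a better embedding cannot remove the overhead.

In this paper we remove the dependence on $n$ from both the decomposition and the sketch. Our first result strengthens the main theorem of [BK23].

**Theorem 1.1 (String decomposition).** *There is a public-coin algorithm that, given $k\ge1$ and a string $x$, runs in expected time $\widetilde O(|x|)$ and outputs grammars $G^x_1,\dots,G^x_s$ of size $O(k\log^2k)$ each, with $x=\mathrm{eval}(G^x_1)\cdots\mathrm{eval}(G^x_s)$. Suppose that $\mathrm{ED}(x,y)\le k$ and that $G^y_1,\dots,G^y_{s'}$ are produced from $y$ with the same randomness. Then with probability at least $19/20$:*

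1. *$s=s'$;*
2. *$G^x_i\ne G^y_i$ for at most $k$ indices $i$;*
3. *$\mathrm{ED}(x,y)=\sum_i\mathrm{ED}(\mathrm{eval}(G^x_i),\mathrm{eval}(G^y_i))$.*

The grammar bound is asymptotically smaller than that of [BK23] for every $k\le n$. Our second result is the sketch.

**Theorem 1.2 (Sketch for edit distance).** *For every $k\ge1$ and $0<\delta\le1/3$ there is a public-coin sketch of*
$$k\cdot 2^{O(\sqrt{\log k\,\log\log k})}\cdot\log(1/\delta)$$
*bits, for strings of any length over any alphabet, with the following property. From the sketches of $x$ and $y$, a comparison algorithm outputs $\mathrm{ED}(x,y)$ if it is at most $k$, and $\infty$ otherwise, with probability at least $1-\delta$. Sketching takes expected time $n\cdot\mathrm{poly}(k,\log n)\log(1/\delta)$, and comparison takes time $\mathrm{poly}(k)\log(1/\delta)$.*

Thus at constant error the sketching complexity of edit distance is $k^{1+o(1)}$, uniformly in the length. To our knowledge, no bound depending only on $k$ was known before. With $\delta=1/n$, the theorem improves on [KS24] whenever $k=n^{o(1)}$. For $k=n^{\Omega(1)}$ the two bounds have the same form.

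The paper [BK23] also constructs a *rolling sketch* of size $\widetilde O(k^2)$. Such a sketch supports appending a symbol and removing the first symbol, which the caller supplies. Comparing two rolling sketches gives the edit distance if it is less than $k$, and $\infty$ otherwise. We show that here the exponent $2$ cannot be improved.

**Theorem 1.3 (Rolling sketch for edit distance).** *Suppose that a rolling sketch answers a comparison correctly with probability at least $2/3$ after any two sequences of at most $k^2$ updates, over an alphabet of size $k$. Then it has $\Omega(k^2)$ bits.*

We do not improve every feature of the earlier results. Our algorithms use a long public random string, the decomposition is not online, and comparison is slower than the $\widetilde O(k^2)$ of [BK23]. The sketch of [KS24] also lists the edit operations, which no sketch of size independent of $n$ can do. Whether size $\widetilde O(k)$ is achievable remains open.

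### 1.1 Related work

Hamming distance has sketches of $O(k\log k)$ bits for every length [HSZZ06]. Fang, Göös, Harms and Hatami [FGHH24] study the wider class of problems with constant randomized communication cost. Theorem 1.2 places edit distance with any fixed threshold in this class. We borrow from this line of work the hashing of coordinates into buckets.

When both strings are available, long periodic stretches can be trimmed without changing a small edit distance. This idea appears in pattern matching [CKW22] and in the kernel of size $\mathrm{poly}(k)$ of Das et al. [DGH+23]. We have to trim each string without seeing the other. The oblivious dimension reduction of Charikar et al. [CGKK18] does not suffice for this, since its distortion is proportional to the factor by which it shortens the string. Their recursive use of random pivots for permutations is related to our use of treaps.

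Our sketch takes several ideas from [KS24]: decomposing at many scales, using grammars that change little under an edit, and watermarking them with a fingerprint derived from [OR07]. Measuring a string by its numbers of distinct substrings follows [RRRS13, KNP23]. Excluding highly periodic substrings from sampling follows [KK19].

### 1.2 Our techniques

As in [BK23], we cut a string at randomly sampled substrings. Our decision to cut also depends on the rounded position of the substring in its current block. We proceed in stages $d=\dots,4D,2D,D$, where $D=\Theta(k)$. After stage $d$, each block consists of $O(d)$ pieces of period at most $d^2$. That stage fails with probability $O(k/d)$, so the failure probabilities form a geometric series and the number of stages does not matter. One more stage reduces the number of distinct substrings in each block.

A block may still be very long, but it is periodic outside $O(k)$ short *cells*. We move the cells close together and obtain a string of length $\mathrm{poly}(k)$. The new positions come from a treap in which each cell is weighted by its distance from periodicity. In expectation, one edit displaces cells of total weight $O(\log k)$. We can therefore apply the Ostrovsky–Rabani embedding at length $\mathrm{poly}(k)$. Shortening loses the relative order of a cell that occurs only in $x$ and a cell that occurs only in $y$. We prove that this order does not affect the distance.

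The sketch is built by recursion on the threshold. A pair of blocks whose distance exceeds a smaller threshold $t$ gets different fingerprints, and both shortened blocks are recovered. The other pairs are handled by the sketch with threshold $t$.

Section 3 presents the decomposition and the sketch. Section 4 proves the lower bound. Section 5 supplies the shortening procedure, and Section 6 lists the parameters.

## 2 Notations and preliminaries

Strings are indexed from $0$. We write $x[i,j)=x[i]\cdots x[j-1]$ and $x[i,\dots]=x[i,|x|)$. Inputs are assumed nonempty, since prepending a common symbol changes no distance. In asymptotic bounds, $\log k$ stands for $\log_2(k+2)$. We put $\kappa=k+1$ and $\mathrm{ED}_\kappa=\min(\kappa,\mathrm{ED})$, which is a metric.

An *alignment* of $x$ and $y$ is a path from $(0,0)$ to $(|x|,|y|)$ in the usual edit graph. Its cost is the number of its edit steps. An occurrence of a substring is *intact* if consecutive zero-cost steps match it to an occurrence in the other string, called its *partner*. For an alignment of cost $e$:

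- partners start at most $e$ positions apart;
- in each string, at most $ew$ occurrences of length $w$ are not intact;
- among any $e+1$ disjoint occurrences, at least one is intact.

Partitions $x=B_1\cdots B_s$ and $y=B'_1\cdots B'_{s'}$ are *compatible* if $s=s'$ and $\sum_i\mathrm{ED}(B_i,B'_i)=\mathrm{ED}(x,y)$. Whenever $s=s'$, this sum is at least $\mathrm{ED}(x,y)$.

Our algorithms attach independent public random values to objects such as substrings. An object gets the same value in the runs on $x$ and on $y$. A *random hash* is a uniform bit string attached in this way. Claims about running time assume $|x|,k\le n$, an alphabet of size $\mathrm{poly}(n)$, and random access to the public random string. Objects are then addressed by their Karp–Rabin fingerprints [KR87].

### 2.1 Periods

Let $\mathrm{per}(u)$ be the least period of $u$. Let $\pi_q(u)$ be the least number of pieces with $\mathrm{per}\le q$ into which $u$ can be cut. Greedily taking longest pieces attains this minimum. The function $\pi_q$ is monotone under taking substrings, is subadditive, and changes by at most $2$ under one edit.

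We use the following standard consequence of the Fine–Wilf theorem [FW65].

**Proposition 2.1.** *If $\mathrm{per}(u)\le q$ and $v$ is a substring of $u$ of length at least $2q$, then $\mathrm{per}(v)=\mathrm{per}(u)$.*

The *root* of such a string $u$ is the lexicographically least rotation of $u[0,\mathrm{per}(u))$. It is also the root of $v$. Its occurrences in $u$ start in a single residue class modulo $\mathrm{per}(u)$.

### 2.2 Grammars

As in [BK23], a grammar $G$ has rules $c\to ab$ and $c\to a^r$ and generates one string $\mathrm{eval}(G)$. Its size is its number of rules.

Let $d_w(x)$ be the number of distinct substrings of $x$ of length $w$. Let $z(x)$ be the least number of phrases in a Lempel–Ziv factorization of $x$. Here each phrase is a single symbol or has an occurrence that starts earlier, possibly overlapping it. The next two bounds are standard (cf. [RRRS13, KNP23]).

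**Lemma 2.2.**

1. *If $x$ has a grammar of size $S$, then $d_w(x)\le Sw$ for all $w\ge2$.*
2. *$z(x)=O\big(\log|x|+\sum_{w=2,4,8,\dots}d_w(x)/w\big)$.*

*Proof.* (1) Charge a substring to the rule at the lowest node of the parse tree that contains one of its occurrences. That occurrence starts among the last $w-1$ symbols of a child. The rule and this offset determine the substring.

(2) Call a dyadic interval *old* if it lies within $x$ and its content also starts at an earlier position. Begin with a dyadic interval covering $x$. Repeatedly halve the intervals of length more than one that meet $x$ and are not old. This yields a factorization. If $[a,a+w)$ is not old and $w\le a\le|x|-2w$, then the $w$ occurrences of length $2w$ starting in $(a-w,a]$ are all leftmost occurrences. So at most $d_{2w}(x)/w+3$ intervals of length $w$ are halved. ∎

**Proposition 2.3 ([CLL+05, Gaw11]).** *A string $x$ of length $m$ has a binary grammar of size $O(z(x)\log m)$ and depth $O(\log m)$, computable in time $\widetilde O(m)$.*

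By the depth bound, any substring of $x$ can be generated with $O(\log m)$ further rules.

### 2.3 Locally consistent parsing

We use the randomized parsing known as recompression [MSU97, Jeż16, GKK+18]. We prove the properties that we need.

**Lemma 2.4.** *Let $m\ge1$ and $0<\eta<1/2$. For some $L=O(\log(m/\eta))$ there is a random map $\mathrm{Rules}$ from strings of length at most $m$ to sets of $O(L)$-bit records such that, for all $u,u'$:*

1. *$|\mathrm{Rules}(u)|=O(L^2z(u))$;*
2. *$|\mathrm{Rules}(u)\,\triangle\,\mathrm{Rules}(u')|=O(L^2\,\mathrm{ED}(u,u'))$;*
3. *with probability at least $1-\eta$, the two sets determine $u$ and $u'$ up to a common injective renaming of the alphabet.*

*Encoding and decoding take time $\mathrm{poly}(m,L)$.*

*Proof.* Level $0$ is $u$. Level $j$ is obtained by grouping adjacent symbols of level $j-1$. For odd $j$, the groups are the maximal runs of equal symbols. For even $j$, attach a random bit to each symbol, and join two neighbours if their bits are $0,1$ in this order. Each group, of the form $a^r$ with $r\ge1$ or $ab$, becomes a level-$j$ symbol determined by $j$ and the group.

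Name every symbol by a random hash of $O(L)$ bits. For each symbol occurring at levels $1,\dots,L$, record its level, its name, and its rule written with names.

A boundary between two symbols survives a pair of levels with probability at most $3/4$. So for suitable $L$, with probability at least $1-\eta$, both strings collapse to single symbols and no two names collide. This proves (3).

Consider two occurrences of the same string. We claim that the level-$j$ symbols meeting either occurrence consist of a common contiguous *core*, with the same symbols at the same offsets, and at most $2j$ other symbols. This holds for $j=0$. Whether a boundary survives depends only on its two adjacent symbols. Hence the groups formed entirely of core symbols other than the first and the last are the same in both occurrences, and they form the next core. Any other group meeting the occurrence contains one of these two end symbols or one of the $2j$ others. This proves the claim.

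The leftmost occurrence of a level-$j$ symbol is not in the core of a copied Lempel–Ziv phrase. So level $j\ge1$ has at most $2j\,z(u)$ distinct symbols, which gives (1). For a single edit, apply the claim to the common prefix and the common suffix. At most $4j+1$ level-$j$ symbols of either string are missing from the other. The triangle inequality gives (2). ∎

### 2.4 Embedding into $\ell_1$

**Proposition 2.5 ([OR07]).** *Let $m$ and $1/\eta$ be at most $\mathrm{poly}(k)$. There are $\sigma=2^{O(\sqrt{\log k\log\log k})}$ and a random map $\varphi$ from strings of length at most $m$ into $\ell_1$, computable in time $\mathrm{poly}(k)$, such that for any $u,u'$, with probability at least $1-\eta$,*
$$\mathrm{ED}(u,u')\le\|\varphi(u)-\varphi(u')\|_1\le\sigma\,\mathrm{ED}(u,u').$$

Ostrovsky and Rabani prove this for binary strings of equal length. The general case reduces to theirs at the cost of a factor $O(\log k)$, as follows. Pad to length $m$ with a new symbol, which multiplies distances by a factor between $1$ and $2$. Hash each symbol to $O(\log k)$ bits $b_1\cdots b_\ell$, which is injective on the symbols of $u,u'$ with probability at least $1-\eta/2$. Encode the symbol as $110b_10\cdots b_\ell0$. An alignment of cost $e$ of the encodings leaves all but $e$ codewords intact, and their partners are codewords. So the padded strings are at distance at most $2e$.

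## 3 Decomposition algorithm

The algorithm repeatedly refines a partition of $x$. Each stage has a measure of complexity, and it cuts every block until that measure is small. We describe the stages, analyze them, and then derive the sketch.

### 3.1 Algorithm description

Let $D$ be the least power of two that is at least $C_0k$, where $C_0\ge32$ is a sufficiently large constant. Put
$$q=D^2,\qquad \Lambda=\log_2q,\qquad \mu^*(B)=\sum_{w=2,4,\dots,q}d_w(B)/w .$$

We use two splitting procedures. Each *selects* some occurrences of substrings in a block $B$ and cuts $B$ after the first symbol of every selected occurrence. Positions are counted from the start of $B$.

> **Algorithm 1.** $\mathrm{PeriodSplit}_d(B)$, where $Q=d^2$.
>
> 1. Each string $u$ of length $8Q$ with $\mathrm{per}(u)>Q$ is *active* with probability $8/Q$. It also gets a uniform offset $\rho_u\in\{0,\dots,\mathrm{per}(u)-1\}$.
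> 2. Each pair $(u,j)$ with $j\in\mathbb Z$ gets a coin that shows heads with probability $1/d$.
> 3. Select an occurrence of $u$ at position $i$ if $u$ is active and the coin of $\big(u,\lfloor(i+\rho_u)/\mathrm{per}(u)\rfloor\big)$ shows heads.

> **Algorithm 2.** $\mathrm{WordSplit}(B)$.
>
> For each $w\in\{2,4,\dots,q\}$ and each string $u$ of length $w$, with probability $3/(wD\Lambda)$ select all occurrences of $u$.

A splitting procedure is repeated until a measure $\mu$ is at most about $M$ on every block.

> **Algorithm 3.** $\mathrm{Refine}(\mu,M,\mathrm{Split})$.
>
> Initially all blocks are unfinished. While an unfinished block exists, perform a round:
>
> 1. Draw $\theta$ uniformly from $[5M,6M]$, and draw fresh randomness for Split.
> 2. Declare finished every block $B$ with $\mu(B)\le\theta$.
> 3. Apply Split to every block that is still unfinished.

> **Algorithm 4.** $\mathrm{Decompose}(x)$.
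>
> 1. Start with the single block $x$. Let $d_0\ge D$ be the least power of two with $d_0^2\ge|x|$.
> 2. For $d=d_0,d_0/2,\dots,D$, run $\mathrm{Refine}(\pi_{d^2},d,\mathrm{PeriodSplit}_d)$.
> 3. Run $\mathrm{Refine}(\mu^*,D\Lambda,\mathrm{WordSplit})$.

The randomness is indexed by the stage and the round, where a stage in Step 2 is identified by its value of $d$. A stage with $d^2\ge|x|$ makes no cut. We may therefore assume that the runs on two strings start from the same $d_0$.

### 3.2 Correctness of the decomposition algorithm

We prove the following stronger form of Theorem 1.1.

**Theorem 3.1.** *Decompose runs in expected time $\widetilde O(|x|)$ and has these properties.*

1. *Every output block $B$ satisfies $\pi_q(B)\le6D$ and has a grammar of size at most $S=O(k\log^2k)$. The grammar depends only on $B$ and is computable in time $\widetilde O(|B|)$.*
2. *The partitions of any two strings $x,y$ are incompatible with probability at most $\mathrm{ED}(x,y)/(20k)$.*

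Call $\mu$ *$a$-regular* if it vanishes on the empty string, is monotone under taking substrings, and satisfies
$$\mu(uv)\le\mu(u)+\mu(v)+a,\qquad|\mu(u)-\mu(v)|\le a\,\mathrm{ED}(u,v).$$
Every $\pi_Q$ is $2$-regular. The measure $\mu^*$ is $\Lambda$-regular, since an edit or a concatenation creates at most $w$ new substrings of length $w$.

Cuts in two strings *respect* an alignment if they can be paired in order so that each pair is a point of its path. This holds whenever only intact occurrences are selected, each together with its partner.

**Lemma 3.2.** *Let $\mu$ be $a$-regular with $a\le M$, and let $\mathcal C$ be a set of strings closed under taking substrings. Assume:*

- *(A) For $B,B'\in\mathcal C$ and an alignment of cost $e$, the cuts of Split respect the alignment with probability at least $1-\varepsilon e$.*
- *(B) For $B\in\mathcal C$, any fixed occurrence of a substring $u$ with $\mu(u)\ge M$ is cut in its interior with probability at least $7/8$.*

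*Then on $\mathcal C$, Refine outputs blocks with $\mu\le6M$, and each symbol takes part in $O(1)$ rounds in expectation. Its outputs on $B$ and $B'$ are incompatible with probability at most $2(\varepsilon+a/M)\,\mathrm{ED}(B,B')$.*

*Proof.* Call a block *heavy* if $\mu>5M$. A block that is not heavy finishes in the next round.

Fix a block $B$ and $0\le i\le|B|$. Let $u$ be the shortest suffix of $B[0,i)$ with $\mu(u)\ge M$, or all of $B[0,i)$ if there is none. Define the prefix $v$ of $B[i,\dots]$ in the same way. Then $\mu(u),\mu(v)\le M+a$, so $\mu(uv)\le2M+3a\le5M$. By (B), with probability at least $3/4$, every new block $B[l,r)$ with $l\le i\le r$ lies within $uv$ and so is not heavy. This bounds the expected number of rounds.

Now consider a pair of corresponding unfinished blocks at distance $e$, and fix an optimal alignment of the pair. If neither block is heavy, both finish. Otherwise say that an *accident* occurs if exactly one finishes, or if both are split and the cuts do not respect the alignment. This has probability at most $(a/M+\varepsilon)e$.

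If the pair is split without an accident, the distance of each new pair equals the number of edit steps that it contains. Apply the second paragraph to both coordinates of the starting point of an edit step. The step lands in a pair with a heavy block with probability at most $1/2$.

Let $e_j$ be the total distance of the unfinished pairs with a heavy block at the start of round $j$, and set $e_j=0$ after an accident. Then $\mathbb E[e_j]\le2^{1-j}\,\mathrm{ED}(B,B')$. An accident occurs with probability at most $\sum_j(a/M+\varepsilon)\,\mathbb E[e_j]$. If none occurs, the outputs are compatible. ∎

**Lemma 3.3.** *Let $d\ge32$ be a power of two and $Q=d^2$. On $\mathcal C=\{B:\pi_{4Q}(B)\le12d\}$, the procedure $\mathrm{PeriodSplit}_d$ satisfies (A) and (B) with $\mu=\pi_Q$, $M=d$ and $\varepsilon=O(1/d)$.*

*Proof of (A).* We may assume $1\le e\le d$. At most $16Qe$ occurrences of length $8Q$ in the two strings are not intact. One of them is selected with probability at most $16Qe\cdot\frac8Q\cdot\frac1d=128e/d$.

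Consider an intact occurrence of $u$ at position $i$ of $B$, with partner at $i'$ and $p=\mathrm{per}(u)>Q$. The two are treated differently only if
$$u\text{ is active}\quad\text{and}\quad\lfloor(i+\rho_u)/p\rfloor\ne\lfloor(i'+\rho_u)/p\rfloor .$$
This event has probability at most $8e/Q^2$. It depends only on the *type* $(u,\ i\bmod p,\ i'-i)$.

To count types, cut $B$ into at most $12d$ pieces of period at most $4Q$, and also at both ends of each edit step. This gives at most $14d$ segments. At most $14d\cdot8Q$ occurrences cross a segment boundary. For the intact occurrences inside one segment, $i'-i$ is constant, and $p$ equals the least period of the segment by Proposition 2.1. Their type is thus determined by $i\bmod p$, which takes at most $4Q$ values. So there are at most $168dQ$ types. The union bound over them gives $168dQ\cdot8e/Q^2=O(e/d)$.

*Proof of (B).* Let $v$ occur in $B$ with $\pi_Q(v)\ge d$. Cut $v$ greedily into longest pieces of period at most $Q$. There are at least $d-1$ internal boundaries, and every piece except the last has length at least $Q$. So at least $d-9\ge d/2$ boundaries $b$ satisfy $3Q\le b\le|v|-6Q$. Fix exactly $d/2$ of them.

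For each such $b$ we have $\mathrm{per}(v[b-2Q,b+1))>Q$. If the piece ending at $b$ has length at most $2Q$, this follows from its maximality. If the piece is longer and the inequality failed, the two strings would have the same least period by Proposition 2.1, and the piece could be extended.

Hence the $Q$ occurrences of length $8Q$ that start in $(b-3Q,b-2Q]$ lie in $v$ and have least period above $Q$. These groups of occurrences are disjoint for different $b$. Let $n_u$ be the number of occurrences of $u$ in all the groups, so that $\sum_un_u=Qd/2$.

Two occurrences of $u$ start at least $\mathrm{per}(u)$ positions apart. So they use different coins and lie in different groups, and $n_u\le d/2$. One of these occurrences of $u$ is selected with probability
$$\frac8Q\Big(1-\big(1-\tfrac1d\big)^{n_u}\Big)\ge\frac{6n_u}{Qd}.$$
These events are independent for distinct $u$. All of them fail with probability at most $\exp(-3)<1/8$. ∎

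**Lemma 3.4.** *On all strings, WordSplit satisfies (A) and (B) with $\mu=\mu^*$, $M=D\Lambda$ and $\varepsilon=6/D$.*

*Proof.* Partners are always selected together. Some occurrence that is not intact is selected with probability at most $\sum_w2ew\cdot3/(wD\Lambda)=6e/D$. A substring $v$ with $\mu^*(v)\ge D\Lambda$ contains no selected occurrence with probability at most $\exp(-3\mu^*(v)/(D\Lambda))\le\exp(-3)$. ∎

*Proof of Theorem 3.1.* After stage $d$, every block has $\pi_{d^2}\le6d$. This is the hypothesis of Lemma 3.3 for stage $d/2$. In particular, all output blocks have $\pi_q\le6D$.

If the partitions are compatible before a stage, the distances of corresponding blocks sum to $\mathrm{ED}(x,y)$. By Lemmas 3.2–3.4, compatibility is lost at some stage with probability at most
$$\mathrm{ED}(x,y)\cdot O\Big(\frac1D+\sum_{d=D,2D,4D,\dots}\frac1d\Big)=O\Big(\frac{\mathrm{ED}(x,y)}D\Big).$$
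The hidden constant is absolute, so a large enough $C_0$ gives item 2.

Next, cut an output block $B$ greedily into pieces $Z_1,\dots,Z_g$ of period at most $q$, where $g\le6D$. Let $P_i=Z_i[0,\mathrm{per}(Z_i))$ and $B^\circ=P_1\cdots P_g$. Then $|B^\circ|\le6Dq$. We have $d_w(B^\circ)\le d_w(B)+gw$ for $w\le q$, and $d_w(B^\circ)\le gw$ for $w>q$. Since $\mu^*(B)\le6D\Lambda$, Lemma 2.2 gives $z(B^\circ)=O(k\log k)$.

By Proposition 2.3, $B^\circ$ has a grammar of size $O(k\log^2k)$ and depth $O(\log k)$. Each $Z_i$ is a power of $P_i$ followed by a prefix of $P_i$, so it needs $O(\log k)$ further rules. This proves item 1.

It remains to bound the time. The measures of a block $B$ are computable in time $\widetilde O(|B|)$, using the prefix function and suffix sorting. In PeriodSplit we toss the activity coin first, and compute $\mathrm{per}(u)$ in time $O(Q)$ only if it succeeds. This takes expected time $O(|B|)$.

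In each round we address substrings by fresh fingerprints of $O(\log n)$ bits, chosen so that a collision within a given pair of blocks has probability at most $1/(20nD)$. Conditions (A) and (B) tolerate this additional error. There are $O(\log n)$ stages, so the expected time is $\widetilde O(|x|)$. ∎

### 3.3 Encoding a block

From now on, a *block* is a string that satisfies item 1 of Theorem 3.1. Put $\eta=1/(1000k)$. The next theorem is proved in Section 5.

**Theorem 3.5.** *There is a randomized procedure, running in time $|B|\cdot\mathrm{poly}(k)$, that either declares a block $B$ bad or outputs three objects:*

- *a string $\psi(B)$ of length at most $m=\mathrm{poly}(k)$;*
- *a finitely supported integer vector $v(B)$;*
- *a set $\mathrm{Cells}(B)$ of $O(k)$ records of $O(\log k)$ bits each.*

*For two blocks, let $\mathrm{dist}(B,B')=\kappa$ if either is bad, and otherwise let*
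$$\mathrm{dist}(B,B')=\min\big(\kappa,\ \mathrm{ED}(\psi(B),\psi(B'))+2\|v(B)-v(B')\|_1\big).$$
*Then the following hold.*

1. *If neither block is bad, then $z(\psi(B))=O(S\log k)$ and $|\mathrm{Cells}(B)\,\triangle\,\mathrm{Cells}(B')|\le\|v(B)-v(B')\|_1$.*
2. *Always $\mathrm{dist}(B,B')\ge\mathrm{ED}_\kappa(B,B')$.*
3. *If $1\le\mathrm{ED}(B,B')\le k$, then $\mathbb E[\mathrm{dist}(B,B')]=O(\mathrm{ED}(B,B')\log k)$.*
4. *With probability at least $1-5\eta$, neither block is bad and $\mathrm{ED}_\kappa(B,B')$ can be computed in time $\mathrm{poly}(k)$ from $\mathrm{Cells}(B)$, $\mathrm{Cells}(B')$, $\psi(B)$ and $\psi(B')$. The two strings need only be known up to a common injective renaming of the alphabet.*

We use it to encode blocks. Close blocks get similar encodings, and the difference between the encodings of distant blocks reveals their distance.

**Lemma 3.6.** *Let $0\le t<k$. There is a random map $\mathrm{Enc}$ from blocks to subsets of a universe of size $\mathrm{poly}(k)$ such that, for blocks $B,B'$ at edit distance $e$:*

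1. *If $e\le k$, then $\mathbb E\,|\mathrm{Enc}(B)\,\triangle\,\mathrm{Enc}(B')|\le e\cdot\frac{k}{t+1}\,\sigma\,\mathrm{polylog}(k)$.*
2. *With probability at least $1-10\eta$, a $\mathrm{poly}(k)$-time decoder that is given $\mathrm{Enc}(B)\,\triangle\,\mathrm{Enc}(B')$ either outputs $\mathrm{ED}_\kappa(B,B')$ or correctly reports that $e\le t$.*

*Proof.* If $B$ is not bad, let $\mathrm{Desc}(B)$ be the disjoint union of $\mathrm{Rules}(\psi(B))$ and $\mathrm{Cells}(B)$. Let
$$\Psi(B)=\big(\varphi(\psi(B)),\,2v(B)\big),\qquad\gamma=(t+1)/\ln(1/\eta).$$
Round the $j$-th coordinate $\xi$ of $\Psi(B)$ to $\lfloor\xi/\gamma+U_j\rfloor$, where the $U_j$ are independent and uniform in $[0,1)$. Let $\mathrm{fp}(B)$ be a random hash of the rounded vector with $\lceil\log_2(1/\eta)\rceil$ bits. For bad $B$, let $\mathrm{Desc}(B)$ be one dummy record and let $\mathrm{fp}(B)=0$. Define
$$\mathrm{Enc}(B)=\{\mathrm{fp}(B)\}\times\mathrm{Desc}(B).$$
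Two vectors at $\ell_1$-distance $\alpha$ are rounded differently with probability at most $\alpha/\gamma$. They are rounded identically with probability at most $\exp(-\alpha/\gamma)$.

(1) Assume $e\ge1$. Lemma 2.4 and Theorem 3.5(1) give
$$|\mathrm{Desc}(B)|\le k\,\mathrm{polylog}(k),\qquad|\mathrm{Desc}(B)\,\triangle\,\mathrm{Desc}(B')|\le\mathrm{dist}(B,B')\,\mathrm{polylog}(k).$$
When $\mathrm{dist}=\kappa$, the second bound follows from the first. Conditioned on the outcome of shortening,
$$\Pr[\mathrm{fp}(B)\ne\mathrm{fp}(B')]\le\sigma\,\mathrm{dist}(B,B')/\gamma+\eta .$$
This follows from Proposition 2.5 when $\mathrm{dist}<\kappa$, and it is trivial otherwise. Different fingerprints contribute at most $k\,\mathrm{polylog}(k)$ elements to the symmetric difference. Take expectations and use Theorem 3.5(3).

(2) If fewer than two fingerprints appear in the symmetric difference, the decoder reports $e\le t$. Otherwise it has both descriptions in full. It then recovers the shortened strings by Lemma 2.4 and applies Theorem 3.5(4). These two statements together fail with probability at most $6\eta$.

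Suppose that $e>t$ and neither block is bad. Except with probability $\eta$, we have $\|\Psi(B)-\Psi(B')\|_1\ge\mathrm{dist}(B,B')\ge t+1$. In that case the fingerprints agree with probability at most $2\eta$. The total error is less than $10\eta$. ∎

### 3.4 Edit distance sketch

The recursion needs sketches that change little under a single edit. A *$(k,K)$-sketch* is a random map $F$ from strings to $\{0,1\}^N$, with $N\le K(k+1)$, such that for all $x,y$:

- $\mathbb E[\mathrm{Ham}(F(x),F(y))]\le K\cdot\mathrm{ED}(x,y)$;
- a decoder that is given $F(x)\oplus F(y)$ outputs $\min(k+1,\mathrm{ED}(x,y))$ with probability at least $3/4$.

A two-bit random hash is a $(0,2)$-sketch.

**Lemma 3.7.** *Let $0\le t<k$. If a $(t,K)$-sketch exists, then a $(k,K')$-sketch exists with*
$$K'=\Big(K\log k+\frac k{t+1}\,\sigma\,\mathrm{polylog}(k)\Big)\cdot O(\log(kK)).$$

*Proof.* We first build a long vector $V(x)$ and then compress it. All components use independent randomness.

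*The long vector.* Take $c=O(\log k)$ independent copies $F_1,\dots,F_c$ of the given sketch, so that their majority answer is wrong with probability at most $\eta$. Decompose $x$ into $B_1,\dots,B_s$ by Theorem 3.1. For each $i$, concatenate three bit strings:

- a *checksum*, which is a random hash of $(i,B_i)$ with $\lceil\log_2(1/\eta)\rceil$ bits;
- the characteristic vector of $\mathrm{Enc}(B_i)$;
- $F_1(B_i)\cdots F_c(B_i)$.

Assign each index $i$ at random to one of $100\kappa^2$ buckets, and XOR the strings within each bucket. The vector $V(x)$ consists of all the buckets and a seven-bit random hash of $s$. Its length is $K\cdot\mathrm{poly}(k)$.

We decode $V(x)\oplus V(y)$ as follows. Output $\kappa$ if the hashes of the numbers of blocks differ, or if more than $k$ buckets have a nonzero checksum. Otherwise apply the decoder of Lemma 3.6 to each bucket with a nonzero checksum. If it reports distance at most $t$, use the majority answer of $F_1,\dots,F_c$ for that bucket. Output the sum of the distances, capped at $\kappa$.

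Fix the two partitions. We claim that with probability at least $0.97$ the output is $\kappa$ if $s\ne s'$, and is $\min(\kappa,\sum_i\mathrm{ED}(B_i,B'_i))$ if $s=s'$.

The first case fails with probability $1/128$. In the second case, equal blocks cancel. Consider the indices with $B_i\ne B'_i$, or $\kappa$ of them if there are more. They fall into distinct buckets except with probability $1/200$. These buckets have nonzero checksums except with probability $\kappa\eta$. If there are at most $k$ such indices, all their distances are computed correctly, up to the cap, except with probability $11k\eta$. This proves the claim.

If $\mathrm{ED}(x,y)\le k$ and the fixed partitions are compatible, summing over the blocks gives
$$\mathbb E[\mathrm{Ham}(V(x),V(y))]\le K_1\,\mathrm{ED}(x,y),\qquad K_1=O(K\log k)+\frac k{t+1}\,\sigma\,\mathrm{polylog}(k).\tag{1}$$

*Compression.* We use the usual hashing scheme for sparse recovery (cf. [CM05]). Let $\lambda=\lceil20kK_1\rceil$. In each of $r=O(\log(kK))$ rows, assign the coordinates of $V$ at random to $8\lambda$ counters, and store the XOR of each counter. Append seven uniformly random parity checks of $V$. The result is $F(x)$. It is linear in $V(x)$ and has length $N=8\lambda r+7$.

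Given $F(x)\oplus F(y)$, the decoder forms a candidate for $V(x)\oplus V(y)$ by setting each coordinate to the majority of its $r$ counters. It accepts the candidate if the parity checks hold and the candidate has no more ones than $F(x)\oplus F(y)$. It decodes an accepted candidate as above, and otherwise outputs $\kappa$.

A wrong candidate is accepted with probability at most $1/128$. Suppose that $V(x)\oplus V(y)$ has at most $\lambda$ ones. In a given row, a coordinate shares its counter with another nonzero coordinate with probability at most $1/8$. By the Chernoff and union bounds, with probability at least $0.99$ every coordinate avoids this in a majority of the rows. Then the candidate is correct. Each of its ones has a nonzero counter of its own, so it is accepted.

*Correctness.* If $\mathrm{ED}(x,y)\le k$, there are four sources of error:

- incompatible partitions, with probability at most $1/20$;
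- more than $\lambda$ ones, with probability at most $1/20$ by (1) and Markov's inequality;
- failed recovery, with probability at most $0.01$;
- failed decoding of the long vector, with probability at most $0.03$.

If $\mathrm{ED}(x,y)>k$, then either $s\neq s'$ or the block distances sum to more than $k$. The output is then $\kappa$ except with probability $1/128+0.03$. In both cases the error is below $1/4$.

*Expansion.* Each bit of $V$ affects at most $r+7$ bits of $F$. For $\mathrm{ED}(x,y)\le k$, inequality (1) and Theorem 3.1(2) give
$$\mathbb E[\mathrm{Ham}(F(x),F(y))]\le(r+7)K_1\,\mathrm{ED}(x,y)+N\cdot\frac{\mathrm{ED}(x,y)}{20k}=O(rK_1)\,\mathrm{ED}(x,y).$$
For larger distances the same bound follows from $N=O(krK_1)$. ∎

*Proof of Theorem 1.2.* We may assume that $k$ exceeds a large constant. Let $b=2^{\lceil\sqrt{\log k\log\log k}\rceil}$, $k_0=k$ and $k_{i+1}=\lfloor k_i/b\rfloor$. The sequence reaches $0$ after $\ell=O(\sqrt{\log k/\log\log k})$ steps, and $k_i/(k_{i+1}+1)\le b$.

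Start from the $(0,2)$-sketch and apply Lemma 3.7 along this sequence in reverse. As long as $K\le k$, each step gives $K'\le CK\log^2k+b\sigma\log^Ck$ for an absolute constant $C$. So throughout,
$$K\le(C\log^2k)^{\ell}\,(2+\ell b\sigma\log^Ck)=2^{O(\sqrt{\log k\log\log k})},$$
which is indeed at most $k$. The final sketch has at most $K(k+1)$ bits.

Each level of the recursion multiplies the total length of the strings being sketched by $O(\log k)$. The total length therefore stays below $nk^{o(1)}$, and each symbol costs expected time $\mathrm{poly}(k,\log n)$. Addressing objects by fingerprints adds an arbitrarily small constant to the error.

In the decoder, the inputs of the recursive calls are disjoint parts of an accepted candidate. Hence the inputs at any one depth contain at most $K(k+1)$ ones in total. A call whose input has $j$ ones makes $O(j\log k)$ recursive calls. So there are $\mathrm{poly}(k)$ calls, each taking time $\mathrm{poly}(k)$.

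Taking the majority answer of $O(\log(1/\delta))$ independent copies reduces the error to $\delta$. ∎

## 4 Rolling sketch for edit distance

In this section we prove Theorem 1.3. We show that a single substitution lets the holder of two rolling sketches read the $\Omega(k)$ symbols that precede it. We repeat this $\Omega(k)$ times.

Let $r=\lfloor k/5\rfloor\ge1$. For $i=1,\dots,r$, take a separate alphabet $\{0_i,1_i,2_i\}$ and an independent uniform string $U_i\in\{0_i,1_i\}^r$. Put
$$X_i=(0_i1_i)^{r+1}\,U_i\,2_i,\qquad Y_i=(0_i1_i)^{r+1}\,U_i\,1_i .$$
Let $X=X_1\cdots X_r$ and $Y=Y_1\cdots Y_r$. Appending either string and then removing a prefix takes at most $2r(3r+3)\le k^2$ updates.

For $0\le a\le b\le3r+1$, the *query* $(i,a,b)$ asks whether $Y_i[b,\dots]$ is a subsequence of $X_i[a,\dots]$.

**Lemma 4.1.** *Let $x=X_i[a,\dots]X_{i+1}\cdots X_r$ and $y=Y_i[b,\dots]Y_{i+1}\cdots Y_r$. The answer to $(i,a,b)$ is yes if and only if $\mathrm{ED}(x,y)=(b-a)+(r-i)$. This number is less than $k$.*

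*Proof.* Since $|x|-|y|=b-a$, an alignment costs at least $b-a$ plus the number of symbols of $y$ that are inserted or substituted. The alphabets are disjoint, and $Y_j$ is not a subsequence of $X_j$. So each $Y_j$ with $j>i$ contains such a symbol. If the answer is no, then so does $Y_i[b,\dots]$. If the answer is yes, then $b-a$ deletions and $r-i$ substitutions suffice. Finally, $(b-a)+(r-i)\le4r<k$. ∎

A query can therefore be answered from copies of the sketches of $X$ and $Y$, provided that we know the prefixes to be removed.

**Lemma 4.2.** *A deterministic procedure finds $U_1,\dots,U_r$ with at most $4r^2$ queries. Before each query, the earlier answers determine the prefixes to be removed.*

*Proof.* We treat $i=1,\dots,r$ in order. The string $U_i$ occupies positions $b=2r+2,\dots,3r+1$. Let $a(b)$ be the largest $a$ such that $Y_i[b,\dots]$ is a subsequence of $X_i[a,\dots]$.

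This number exists, because $Y_i[b,\dots]$ has length at most $r+1$ and so is a subsequence of $(0_i1_i)^{r+1}$. We have $a(b)<b$, because $X_i[b,\dots]$ and $Y_i[b,\dots]$ are different strings of equal length. Also $a(b)$ is nondecreasing in $b$. By maximality,
$$Y_i[b]=X_i[a(b)].$$
So the symbol at position $b$ is a copy of a known earlier symbol, and it suffices to find $a(b)$.

Keep a pointer $a$, initially $0$. For each $b$ in order, increase $a$ while the answer to $(i,a+1,b)$ is yes. This finds $a(b)$. It removes only symbols before position $b$ of the $i$-th part, and these are known. For each $i$ there are at most $3r$ positive answers and $r$ negative ones. ∎

*Proof of Theorem 1.3.* Let $Z$ consist of $c$ independent pairs of sketches of $X$ and $Y$. Choose the constant $c$ so that the majority answer to any fixed query is wrong with probability at most $1/100$. Let $\omega$ be all the randomness of the sketching algorithms, and let $U=(U_1,\dots,U_r)$.

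Let $A_1,\dots,A_{4r^2}$ be the true answers in the procedure of Lemma 4.2, padded with zeros. For fixed $U$, the $j$-th query is a fixed pair of update sequences. So $A_j$ can be predicted from $A_1,\dots,A_{j-1}$, $Z$ and $\omega$ with error at most $1/100$. By Fano's inequality, its entropy given these variables is less than $1/8$.

The answers determine $U$, so $H(U\mid Z,\omega)\le r^2/2$. On the other hand $H(U\mid\omega)=r^2$. Hence $H(Z)\ge r^2/2$, and one of the $2c$ sketches needs $\Omega(k^2)$ bits. ∎

## 5 Shortening a block

Here we prove Theorem 3.5. Put
$$f=6D+2k,\qquad R=4\kappa q,\qquad\tau=q^4+10fR/\eta,\qquad T=(4f+6)\tau .$$
We define the procedure on all strings with $\pi_q\le f$. These include every string within distance $k$ of a block.

### 5.1 Moving cells

A *marking* of $x$ is a sequence of disjoint intervals, called *cells*, of which the first starts at $0$ and the last ends at $|x|$. Inner cells have length $\tau$. The first and last cells have length at most $\tau$, and at least $R$ unless they are the same cell.

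For two consecutive cells, the last $R$ symbols of the left cell and the first $R$ symbols of the right cell are called *margins*. The two margins together with the gap between them form a *link*. We require every link to have period at most $q$. By Proposition 2.1, a link and its margins have the same least period and the same root. A marked string is determined by the contents and positions of its cells.

A *layout* $\Delta$ gives each cell an integer displacement that is divisible by the least period of each of its margins. The first cell must stay in place, and the displaced cells must be disjoint and keep their order. Displacing the cells changes each link by a whole number of periods. We write $x^\Delta$ for the resulting marked string.

Suppose that both margins of an inner cell $J$ have the same root $P$. The *body* of $J$ extends from the first occurrence of $P$ in its left margin through the last occurrence of $P$ in its right margin. Define the *weight*
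$$\mathrm{wt}(J)=\min_{j\ge0}\mathrm{ED}_\kappa(\text{body of }J,\ P^j).$$
All other cells, including the first and the last, have weight $\kappa$.

The first lemma bounds the cost of moving cells within one string.

**Lemma 5.1.** *For layouts $\Delta,\Delta'$ of $x$,*
$$\mathrm{ED}_\kappa(x^\Delta,x^{\Delta'})\le2\sum_{J:\ \Delta_J\ne\Delta'_J}\mathrm{wt}(J).$$

*Proof.* We may assume that every cell in the sum has weight less than $\kappa$. Consider a maximal sequence of consecutive cells in the sum, with bodies $W_1,\dots,W_r$. It lies between two cells on which the layouts agree, and all the links between these two cells have the same root $P$.

Fix an occurrence of $P$ in each of the two facing margins of these two cells. Between these occurrences, both strings have the form $P^{a_0}W_1P^{a_1}\cdots W_rP^{a_r}$, with the same value of $\sum_ia_i$. Replacing each $W_i$ by a nearest power of $P$ turns both into the same string. In each string, the cost is the total weight of these $r$ cells. ∎

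The second lemma moves cells in two strings at once. Two marked strings are *matched* if their last cells start at the same position, and any cell of one and any cell of the other are disjoint, equal as intervals, or both last. Cells that meet are identified and called *shared*. In particular, the first and last cells are shared.

**Lemma 5.2.** *Let $x,y$ be matched. Let $\Delta$ give one displacement to each of their cells, so that it is a layout of both strings and $x^\Delta,y^\Delta$ are matched with the same shared cells. Then $\mathrm{ED}_\kappa(x^\Delta,y^\Delta)=\mathrm{ED}_\kappa(x,y)$.*

Note that $\Delta$ may reverse the order of a cell that belongs only to $x$ and a cell that belongs only to $y$.

*Proof.* The hypothesis is symmetric in the two pairs, by taking $-\Delta$. So it suffices to assume $\mathrm{ED}(x,y)\le k$ and to transform $(x,y)$ into $(x^\Delta,y^\Delta)$ without increasing the distance.

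List the cells of both strings together by position. A *corridor* is the gap between two neighbours in this list, extended by $R$ positions on each side. It lies within a link of $x$ and within a link of $y$.

Fix an optimal alignment. Any window of $R$ positions in a corridor contains $\kappa$ disjoint segments of $x$ of length $2q$, each at least $k$ positions from the ends of the window. One of them is intact, and its partner lies in the window. Hence the two links have the same root $P$. We use two operations.

*Pumping.* Duplicate or delete the first $|P|$ symbols of such an intact segment and of its partner. This does not increase the distance. It changes the length of the corridor by $|P|$ and shifts all later cells accordingly. We delete only when the gap has length at least $|P|$.

*Swapping.* Let $J<J'$ be neighbours in the list, where $J$ belongs only to $x$ and $J'$ only to $y$. The opposite case is symmetric. Consider the corridors before, between and after them. The first two lie in one link of $y$, and the last two lie in one link of $x$. So all three have the same root $P$.

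Pump each of the three by a multiple of $q!$ until it has length at least $5R$. In each of them, choose a point of an optimal alignment at which both strings continue with $P$, more than $k$ positions away from all cells. Such a point exists in an intact segment of the middle window. The three points give factorizations
$$x=x_0x_1x_2x_3,\qquad y=y_0y_1y_2y_3,\qquad\sum_i\mathrm{ED}(x_i,y_i)=\mathrm{ED}(x,y),$$
in which $x_2$ and $y_1$ are powers of $P$.

Replace the strings by $x_0x_2x_1x_3$ and $y_0y_2y_1y_3$. The distance does not increase. The effect is to displace $J$ by $|x_2|$ and $J'$ by $-|y_1|$. Both stay between the same outer neighbours. Since $|x_0x_2|$ and $|y_0y_2|$ differ by at most $k$, the cell $J'$ now lies entirely before $J$. Every cell has been displaced by a multiple of the least periods of its margins.

Now suppose that the order of the list differs from its order in the target pair. Then some two neighbours are in the wrong order. They cannot belong to a common string, because a layout preserves the order within each string. So we can swap them. After finitely many swaps the order is correct.

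At this point, the current and target positions of each cell agree modulo the least periods of its margins. Hence the length of each corridor agrees with its target length modulo its least period. Pumping each corridor completes the transformation. ∎

### 5.2 The shortening procedure

Let $\pi_q(x)\le f$.

*Choosing the cells.* Draw $\rho$ uniformly from $\{1,\dots,\tau\}$. The *grid points* $\rho,\rho+\tau,\rho+2\tau,\dots$ divide the nonnegative integers into intervals $I_0,I_1,\dots$, where $I_0=[0,\rho)$. Declare $x$ bad unless each grid point $g$ satisfies one of two conditions:

- $g\ge|x|+R$; or
- $R\le g\le|x|-R$ and $\mathrm{per}(x[g-R,g+R))\le q$.

The test succeeds if no grid point is within distance $R$ of the at most $f+1$ endpoints of the periodic pieces of $x$. So it fails with probability at most $(f+1)(2R+1)/\tau\le\eta$.

If the test succeeds, the nonempty intervals $I_c\cap[0,|x|)$ form a marking. We refer to these cells by their indices $c$. Drop the cells of weight zero. The body of such a cell is a power of its root, so the cell merges with its two links into one link, and we still have a marking. An inner cell contained in one periodic piece has weight zero. Therefore at most $f+1$ cells remain.

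*Choosing the layout.* Give each remaining cell $c\ge1$ the *tokens* $(c,1),\dots,(c,\mathrm{wt}(c))$. Order the tokens lexicographically and attach independent random priorities to them. Build their treap [SA96], which is the binary search tree in which every token has the least priority in its subtree. There are at most $(f+1)\kappa$ tokens. By the standard height bound for random search trees, there is $h=O(\log k)$ such that the height exceeds $h$ with probability at most $\eta$. If it does, declare $x$ bad.

A token reached from the root by the path $\beta\in\{0,1\}^{\le h}$ gets as its label the integer with binary digits $\beta\,1\,0^{h-|\beta|}$. Labels are positive and increase in the order of the tokens. The *representative* of a cell is its token of least priority, and $\mathrm{lab}(c)$ is the label of the representative.

Put $\Delta_0=0$. For $c\ge1$, let $\Delta_c$ be the least integer that is divisible by the least periods of the margins of $c$ and moves the start of $c$ to a position at least $\mathrm{lab}(c)\,T$. The new start is less than $\mathrm{lab}(c)\,T+q^2$, so $\Delta$ is a layout.

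*The output.*

- $\psi(x)=x^\Delta$. Its length is at most $m=2^{h+1}T=\mathrm{poly}(k)$.
- $v(x)$ has value $\mathrm{wt}(c)$ at coordinate $(c,\Delta_c)$ for each remaining cell $c$, and is zero elsewhere.
- $\mathrm{Cells}(x)$ has one record for each remaining cell $c$. It consists of the start of the cell in $\psi(x)$ and the *name* of the cell, which is a random hash of $c$ with $O(\log k)$ bits.

All steps take time $|x|\cdot\mathrm{poly}(k)$.

### 5.3 Proof of Theorem 3.5

*Item 1.* A substring of $\psi(B)$ of length $w$ lies in a cell, crosses the end of a cell, or lies in a gap. In the first case it occurs in $B$. The second case covers $O(fw)$ occurrences. In the third case, it also occurs in a margin if $w\le q$, and each gap has at most $q<w$ distinct such substrings if $w>q$. So $d_w(\psi(B))\le d_w(B)+O(fw)$. The two parts of Lemma 2.2 now give $z(\psi(B))=O(S\log k)$.

A record that lies in just one of $\mathrm{Cells}(B)$ and $\mathrm{Cells}(B')$ comes from a coordinate at which just one of $v(B),v(B')$ is nonzero. This gives the second bound.

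*Item 2.* Let neither $x$ nor $y$ be bad, and put $\nu=\|v(x)-v(y)\|_1$. We prove the stronger statement
$$\big|\mathrm{ED}_\kappa(x,y)-\mathrm{ED}_\kappa(\psi(x),\psi(y))\big|\le2\nu.\tag{2}$$

We may assume $\nu<\kappa$. Call a cell *fixed* if it remains in both strings and has the same displacement in both. The weights of the other cells, summed over both strings, total at most $\nu$. So the cells of weight $\kappa$ are fixed. It follows that the two last cells have the same index, and $x,y$ are matched.

We define a common layout $\Gamma$. Fixed cells keep their displacements. Consecutive fixed cells are then separated by at least $T-\tau-q^2\ge(2f+2)\cdot2\tau$ positions. So each of the at most $2f+2$ other cells can be given its own slot of length $2\tau$, in the order of indices. A cell has at most four margins in the two strings, and $q^4\le\tau$. Hence it fits in its slot with a displacement divisible by the least periods of all its margins.

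Lemma 5.2 gives $\mathrm{ED}_\kappa(x^\Gamma,y^\Gamma)=\mathrm{ED}_\kappa(x,y)$. Lemma 5.1 gives
$$\mathrm{ED}_\kappa(x^\Gamma,\psi(x))+\mathrm{ED}_\kappa(y^\Gamma,\psi(y))\le2\nu .$$
Now (2) follows from the triangle inequality.

*Item 3.* The function $\mathrm{dist}$ satisfies the triangle inequality. All strings along a shortest sequence of edits from $B$ to $B'$ have $\pi_q\le f$. So it suffices to prove $\mathbb E[\mathrm{dist}(x,y)]=O(\log k)$ for two such strings at distance one.

With probability at least $1-5\eta$, neither string is bad and no grid point is within distance $R+1$ of the edit. The complementary event contributes at most $5\eta\kappa=O(1)$ to the expectation, so we assume that it does not occur.

The same grid points then lie inside both strings. Around each of them, the two windows of length $2R$ are equal or shifted by one position, so they have the same root. Consequently, the bodies of a cell in $x$ and in $y$, when defined, differ only by whole copies of the root at their ends, except that one cell also contains the edit. Adding a copy of $P$ at an end of a string does not change its distance to the nearest power of $P$. So all weights agree, except that one may change by $1$.

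If the token sets are equal, then $\nu=0$. Otherwise one of them has one extra token $t$. Let $A$ be the subtree of $t$ in the larger treap. Tokens outside $A$ have the same path in both treaps. So a cell whose representative in the larger treap lies outside $A$ has the same label and displacement in $x$ and $y$. If the representative lies in $A$, then so do all tokens of the cell, because they are descendants of the representative. Hence $\nu\le1+2|A|$.

A token that is $j$ places away from $t$ lies in $A$ exactly when $t$ has the least priority among the $j+1$ tokens from one to the other. The priorities are independent of the grid, so for a fixed grid this has probability $1/(j+1)$. Thus $\mathbb E|A|=O(\log k)$. By (2) we have $\mathrm{dist}(x,y)\le1+4\nu$, and item 3 follows.

*Item 4.* With probability at least $1-5\eta$, neither block is bad and distinct cell indices of the two blocks have distinct names. The decoder then knows the contents of all cells, their order within each block, and which of them are shared.

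If the last cells have different names, some grid point is at least $R$ beyond the end of one block and at least $R$ before the end of the other. The lengths then differ by more than $k$, and the decoder outputs $\kappa$.

Otherwise $B$ and $B'$ are matched. The decoder chooses any order of all the cells that extends the two known orders. Such an order exists, because the order of indices is one. It leaves the first cell at position $0$. It places the $i$-th subsequent cell at a position in $[2i\tau,2i\tau+q^4)$ that satisfies two conditions:

- If the cell belongs to $B$, the position is congruent to its start in $\psi(B)$ modulo the least periods of its margins in $B$.
- If the cell belongs to $B'$, the same holds for $B'$.

The original start of the cell satisfies all these congruences, so the interval contains a solution. Every solution differs from the original start by a multiple of each of these periods.

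Filling in the links now yields $B^\Gamma$ and $B'^\Gamma$, up to the renaming of the alphabet, for a layout $\Gamma$ as in Lemma 5.2. These strings have length $\mathrm{poly}(k)$, and their distance $\mathrm{ED}_\kappa$ equals $\mathrm{ED}_\kappa(B,B')$. The decoder computes it by dynamic programming. ∎

## 6 Table of parameters

| Definition | Asymptotics | Meaning | Reference |
|---|---|---|---|
| $\kappa=k+1$ | $k$ | cap on distances | Section 2 |
| $\sigma$ | $2^{O(\sqrt{\log k\log\log k})}$ | distortion at length $\mathrm{poly}(k)$ | Proposition 2.5 |
| $D$ | $k$ | parameter of the last stages | Section 3.1 |
| $q=D^2$ | $k^2$ | bound on the periods of pieces | Section 3.1 |
| $\Lambda=\log_2q$ | $\log k$ | number of sampled lengths | Section 3.1 |
| $S$ | $k\log^2k$ | grammar size | Theorem 3.1 |
| $\eta=1/(1000k)$ | $1/k$ | error unit for a pair of blocks | Section 3.3 |
| $f=6D+2k$ | $k$ | number of periodic pieces | Section 5 |
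| $R=4\kappa q$ | $k^3$ | margin length | Section 5 |
| $\tau=q^4+10fR/\eta$ | $k^8$ | cell length | Section 5 |
| $T=(4f+6)\tau$ | $k^9$ | spacing of labels | Section 5 |
| $m=2^{h+1}T$ | $\mathrm{poly}(k)$ | length of a shortened block | Section 5.2 |

## References

[BK23] S. Bhattacharya, M. Koucký. Locally consistent decomposition of strings with applications to edit distance sketching. STOC 2023. arXiv:2302.04475.

[BZ16] D. Belazzougui, Q. Zhang. Edit distance: sketching, streaming, and document exchange. FOCS 2016.

[CGKK18] M. Charikar, O. Geri, M. P. Kim, W. Kuszmaul. On estimating edit distance: alignment, dimension reduction, and embeddings. ICALP 2018.

[CKW22] P. Charalampopoulos, T. Kociumaka, P. Wellnitz. Faster pattern matching under edit distance. FOCS 2022.

[CLL+05] M. Charikar, E. Lehman, D. Liu, R. Panigrahy, M. Prabhakaran, A. Sahai, A. Shelat. The smallest grammar problem. IEEE Trans. Inf. Theory, 2005.

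[CM05] G. Cormode, S. Muthukrishnan. An improved data stream summary: the count-min sketch and its applications. J. Algorithms, 2005.

[DGH+23] D. Das, J. Gilbert, M. Hajiaghayi, T. Kociumaka, B. Saha. Weighted edit distance computation: strings, trees, and Dyck. STOC 2023.

[FGHH24] Y. Fang, M. Göös, N. Harms, P. Hatami. Constant-cost communication is not reducible to $k$-Hamming distance. arXiv:2407.20204.

[FW65] N. J. Fine, H. S. Wilf. Uniqueness theorems for periodic functions. Proc. AMS, 1965.

[Gaw11] P. Gawrychowski. Pattern matching in Lempel-Ziv compressed strings: fast, simple, and deterministic. ESA 2011. arXiv:1104.4203.

[GKK+18] P. Gawrychowski, A. Karczmarz, T. Kociumaka, J. Łącki, P. Sankowski. Optimal dynamic strings. SODA 2018.

[HSZZ06] W. Huang, Y. Shi, S. Zhang, Y. Zhu. The communication complexity of the Hamming distance problem. Inf. Process. Lett., 2006.

[Jeż16] A. Jeż. Recompression: a simple and powerful technique for word equations. J. ACM, 2016.

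[JNW21] C. Jin, J. Nelson, K. Wu. An improved sketching algorithm for edit distance. STACS 2021.

[KK19] D. Kempa, T. Kociumaka. String synchronizing sets: sublinear-time BWT construction and optimal LCE data structure. STOC 2019.

[KNP23] T. Kociumaka, G. Navarro, N. Prezza. Toward a definitive compressibility measure for repetitive sequences. IEEE Trans. Inf. Theory, 2023.

[KPS21] T. Kociumaka, E. Porat, T. Starikovskaya. Small-space and streaming pattern matching with $k$ edits. FOCS 2021.

[KR87] R. M. Karp, M. O. Rabin. Efficient randomized pattern-matching algorithms. IBM J. Res. Dev., 1987.

[KS24] M. Koucký, M. Saks. Almost linear size edit distance sketch. STOC 2024. arXiv:2406.11225.

[MSU97] K. Mehlhorn, R. Sundar, C. Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. Algorithmica, 1997.

[Ope26] OpenAI. Edit distance in $\ell_1$: matching bounds up to constants in the exponent. Preprint, github.com/openai/math, September 2026.

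[OR07] R. Ostrovsky, Y. Rabani. Low distortion embeddings for edit distance. J. ACM, 2007.

[RRRS13] S. Raskhodnikova, D. Ron, R. Rubinfeld, A. Smith. Sublinear algorithms for approximating string compressibility. Algorithmica, 2013.

[SA96] R. Seidel, C. R. Aragon. Randomized search trees. Algorithmica, 1996.
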